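\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[subsection]

\def\H{{\mathbb H}}
\def\R{{\mathbb R}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\begin{center}
{\LARGE\bf On acute-angled hyperbolic polytopes\\ \smallskip of large dimension\\}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{12pt}

\begin{center}
\parbox{12cm}{{\bf Abstract.\ }\small
We prove that in large dimension $d$ every point of an acute-angled
hyperbolic polytope of finite volume lies within distance
$O(1/\sqrt d)$ of almost $d$ facets, and that this is sharp. Nothing
is assumed about the values of the angles or the number of facets.
The absence of hyperbolic Coxeter polytopes in large dimensions is a
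short consequence, and it extends to polytopes that do not generate
discrete groups.}
\end{center}

\bigskip

\section{Introduction.}

A convex polytope is {\it acute-angled} if none of its dihedral angles
exceeds $\pi/2$. The main examples are Coxeter polytopes, whose angles
have the form $\pi/m$. The classical descriptions of Coxeter polytopes
do not depend on this special form of the angles.
H.~S.~M.~Coxeter~\cite{C} showed that every bounded acute-angled
Euclidean polytope is a product of simplices, and
E.~Andreev~\cite{A1} described all acute-angled polytopes of finite
volume in $\H^3$.

In higher-dimensional hyperbolic spaces the situation is different.
E.~Vinberg~\cite{V} proved that compact Coxeter polytopes have
dimension at most $29$, and M.~Prokhorov~\cite{P} and
A.~Khovanskij~\cite{Kh} obtained the bound $995$ for finite volume.
In recent preprints L.~Guo and F.~Zheng~\cite{GZ} lowered the latter
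bound to $81$, and A.~Kolpakov~\cite{K1} obtained $17$ and $57$
respectively. A.~Felikson and P.~Tumarkin~\cite{FT} showed that a
compact Coxeter polytope of dimension greater than $4$ has two disjoint
facets. All these theorems rest on a study of Coxeter diagrams, and
all of them fail for acute-angled polytopes: a small product of
triangles is a counterexample in every large even dimension.

Such counterexamples are tiny. By contrast, for $d\le 8$ there are
right-angled polytopes of finite volume in $\H^d$ containing
arbitrarily large balls; they are unions of copies of the polytopes
from~\cite{PV}, as in~\cite{ALR}. Right angles are no longer available
for $d>8$ \cite{K2}. Still, one might hope to build large acute-angled
polytopes in every dimension, using freely chosen angles and many
facets of very different sizes. Our main result shows that this is
impossible.

\bigskip
\noindent
{\bf Theorem~A.}
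{\it For every $\eps>0$ there are constants $C$ and $d_0$ with the
following property. Let $P\subset\H^d$, $d\ge d_0$, be an acute-angled
polytope of finite volume. Then every point of $P$ lies within distance
$C/\sqrt d$ of at least $(1-\eps)d$ facets. In particular, the inradius
of $P$ is at most $C/\sqrt d$.}

\bigskip
\noindent
Both estimates are sharp in order: the regular ideal cube has inradius
greater than $1/\sqrt d$, and a simplex has only $d+1$ facets. The
closest earlier results known to us are V.~Nikulin's theorem on narrow
parts of acute-angled polytopes~\cite{N} and the estimates
of~\cite{K1,K2} for Coxeter and right-angled polytopes. Nikulin's
theorem finds one narrow place in a polytope, whereas Theorem~A
applies at every point.

Theorem~A gives a geometric reason for the absence of Coxeter
polytopes: their inradius is bounded below independently of the
dimension. This lower bound does not require discreteness, so we obtain
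the following.

\bigskip
\noindent
{\bf Theorem~B.}
{\it For every $\delta>0$ there is $d_0$ such that no polytope of
finite volume in $\H^d$, $d\ge d_0$, has all its dihedral angles in the
set
$$\{\pi/2,\ \pi/3,\ \pi/4\}\cup(0,\,\pi/4-\delta].$$
The statement is false for $\delta=0$.}

\bigskip
\noindent
For $\delta=\pi/20$ this covers all Coxeter polytopes, compact or not,
and the proof uses no counting of faces. We stress that our $d_0$ is
much larger than the bounds quoted above. We do not improve those
bounds, and we do not determine the largest dimension of a Coxeter
polytope.

The phenomenon persists for slightly obtuse angles and disappears by
$2\pi/3$. Call a polytope {\it $\eta$-acute} if any two of its bounding
hyperplanes that intersect form an angle of at most
$\pi/2+\arcsin\eta$. Let $\rho(d,\eta)$ be the supremum of the inradii
of $\eta$-acute polytopes of finite volume in $\H^d$.

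\bigskip
\noindent
{\bf Theorem~C.}
{\it There are absolute constants $C$ and $\eta_0>0$ such that
$$\eta\le\rho(d,\eta)\le C\eta\sqrt{\log(1/\eta)}$$
whenever $0<\eta\le\eta_0$ and $d\ge d_0(\eta)$. On the other hand,
$\rho(d,1/2)=\infty$ for all $d\ge2$.}

\bigskip
\noindent
We give three applications. In them $c$, $C$ and $R$ are positive
absolute constants. The first improves the isoperimetric constant
$d-1$ of $\H^d$ by a factor of order $\sqrt d$.

\begin{cor}\label{iso}
For large $d$, every acute-angled polytope $P\subset\H^d$ of finite
volume satisfies $\Area(\partial P)\ge c\,d^{3/2}\Vol(P)$. The exponent
$3/2$ is optimal.
\end{cor}

\begin{cor}\label{balls}
Let $m$ be large. Consider a family of open balls in $\R^m$ with centers
$z_i$ and radii $\rho_i\le1$, such that
$|z_i-z_j|^2\ge\rho_i^2+\rho_j^2$ for $i\ne j$. Then the set of
uncovered points meets every closed ball of radius $R$ in a set of
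Hausdorff dimension at least $m-e^{-cm}$.
\end{cor}

Thus the Koebe--Andreev--Thurston coverings of the plane by discs with
non-obtuse overlaps have no analogue in large dimension. For congruent
balls, the impossibility of such a covering follows from the packing
bound of G.~Kabatiansky and V.~Levenshtein~\cite{KL}.

\begin{cor}\label{surf}
Let $X$ be a smooth complex projective surface of large Picard number
$n$ whose closed cone of curves is polyhedral, and let $H$ be an ample
divisor. Then at least $(n-1)/2$ irreducible curves $E$ with $E^2<0$
satisfy $(H\cdot E)^2\le C\,H^2\,|E^2|/n$.
\end{cor}

Section~\ref{prelim} contains the basic formulas and the examples.
In Section~\ref{tools} we collect estimates for spherical codes and a
selection lemma based on an idea of E.~Gluskin~\cite{G}. The theorems
and corollaries are proved in Section~\ref{proof}.

Theorems~A and~C are proved together. Seen from a point of $P$, the
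facets at a small distance $t$ form a spherical code with inner
products at most $t^2$. Such a code is too small to block all
directions. So, if few facets are very close to the point, we can make
a step of fixed length without approaching any further facet too
closely. Repeating the step, we escape to infinity inside $P$.

\section{Preliminaries.}
\label{prelim}

We use the hyperboloid model of $\H^d$ in $\R^{d,1}$. A dot denotes the
Euclidean inner product in a tangent space. All logarithms are natural
unless a base is shown.

\subsection{Systems of walls.}

A set $\{e_i\}$ of vectors with $\la e_i,e_i\ra=1$ determines the
{\it walls} $e_i^\perp$ and the convex set
$$P=\{x\in\H^d\mid \la x,e_i\ra\le0\text{ for all }i\}.$$
For $\eta\ge0$ we call the system {\it $\eta$-acute} if
$\la e_i,e_j\ra\le\eta$ for $i\ne j$. A {\it polytope} is given by a
finite system without redundant vectors and has non-empty interior. It
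is $\eta$-acute if and only if its system is.

By a theorem of Andreev~\cite{A2}, the walls of non-adjacent facets of
an acute-angled polytope do not intersect. Hence such a polytope is
$0$-acute, and $\la e_i,e_j\ra\le-1$ for non-adjacent facets.

\begin{lemma}\label{foot}
For a $0$-acute system, the orthogonal projection of a point $x\in P$
to any wall lies in $P$.
\end{lemma}

\begin{proof}
The projection to $e_i^\perp$ is a positive multiple of
$x-\la x,e_i\ra e_i$. The product of this vector with $e_j$, $j\ne i$,
is a sum of two non-positive terms.
\end{proof}

So for acute-angled polytopes the distance from $x\in P$ to a wall
equals the distance to the corresponding facet.

\subsection{Walls seen from a point.}

Fix $x\in P$. Let $r_i$ be the distance from $x$ to $e_i^\perp$, and put
$t_i=\tanh r_i$. Then
$$e_i=x\sinh r_i+u_i\cosh r_i,$$
where $u_i$ is a unit tangent vector at $x$. We have
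\begin{equation}\label{gram}
\la e_i,e_j\ra=\cosh r_i\cosh r_j\,(u_i\cdot u_j-t_it_j).
\end{equation}
In particular, an $\eta$-acute system satisfies
\begin{equation}\label{code}
u_i\cdot u_j\le t_it_j+\eta\qquad(i\ne j).
\end{equation}
Let $x'=x\cosh s+v\sinh s$ be the point at distance $s$ from $x$ in the
direction of a unit tangent vector $v$. Then
\begin{equation}\label{move}
-\la x',e_i\ra=\cosh r_i\,\bigl(t_i\cosh s-(u_i\cdot v)\sinh s\bigr).
\end{equation}
The left-hand side is the hyperbolic sine of the signed distance from
$x'$ to the wall.

\subsection{Examples.}
\label{ex}

In the Klein model centered at $x$, the set $P$ is given by the
inequalities $u_i\cdot y\le t_i$.

\medskip
\noindent
{\bf 1.} By~(\ref{gram}), a bounded acute-angled Euclidean polytope
containing the origin in its interior remains acute-angled when it is
placed inside the Klein ball. This applies to small products of
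equilateral triangles; in a product of at least two triangles any two
facets meet. It also applies to the cube $[-a,a]^d$ with
$a\le1/\sqrt d$, which has finite volume and inradius $\artanh a$.

\medskip
\noindent
{\bf 2.} Let $0<a<1$, and let $\{u_i\}$ be a maximal set of unit vectors
with $u_i\cdot u_j\le a$ for $i\ne j$. By maximality, every unit vector
$v$ satisfies $u_i\cdot v>a$ for some $i$. So the inequalities
$u_i\cdot y\le a$ define a compact polytope, which contains a ball of
radius $\artanh a$. By~(\ref{gram}),
$$\la e_i,e_j\ra\le\frac{a-a^2}{1-a^2}=\frac a{1+a}.$$
Therefore
\begin{equation}\label{lower}
\rho(d,\eta)\ge\artanh\frac{\eta}{1-\eta}\qquad(0<\eta<1/2,\ d\ge2).
\end{equation}

\medskip
\noindent
{\bf 3.} Let $B_n(w)$ be the symmetric tridiagonal $n\times n$ matrix
with diagonal entries $2$ and off-diagonal entries $-w,-1,\dots,-1$.
Expanding along the first row gives
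\begin{equation}\label{det}
\det B_n(w)=2n-w^2(n-1).
\end{equation}
Suppose that $n\ge4$ and $2n/(n-1)<w^2<2(n-1)/(n-2)$. Then the
determinant is negative, while all proper principal submatrices are
positive definite. Hence $\frac12B_n(w)$ is the Gram matrix of a compact
simplex in $\H^{n-1}$. One dihedral angle of this simplex is less than
$\pi/4$, and the others equal $\pi/2$ or $\pi/3$. This proves the last
assertion of Theorem~B.

\section{Technical tools.}
\label{tools}

\subsection{Spherical codes.}

Let $M(d,a)$ be the largest number of unit vectors in $\R^d$ whose
pairwise inner products are at most $a$. Estimates of the following
strength are known from the work of Kabatiansky and
Levenshtein~\cite{KL,L}. We give a direct proof using the tensor power
inequality of L.~Welch~\cite{W}.

\begin{lemma}\label{codes}
Let $d\ge16$.
\begin{itemize}
\item[(a)] If $1/d\le a\le1/(4\sqrt d)$ then $M(d,a)\le9ad^2$.
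\item[(b)] If $0<a\le1/10$ then
$\log M(d,a)\le22\,d\,a^2\log(1/a)+C_0\log^2d$, where $C_0$ is an
absolute constant.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_M$ be such vectors. Put $g_{ij}=u_i\cdot u_j$ and
$T_p=\sum_{g_{ij}<0}|g_{ij}|^p$. Since
$\sum_{i,j}g_{ij}^p=|\sum_iu_i^{\otimes p}|^2\ge0$, we have
\begin{equation}\label{odd}
T_p\le M+M^2a^p\qquad\text{for odd }p.
\end{equation}
The matrix $(g_{ij}^q)$ is positive semidefinite, has trace $M$, and has
rank at most $N_q=\binom{d+q-1}{q}$. Hence
\begin{equation}\label{welch}
\sum_{i,j}g_{ij}^{2q}\ge M^2/N_q.
\end{equation}

(a) Suppose that $M\ge9ad^2$. Then $Ma\ge1$, so $T_1\le2M^2a$ and
$$T_2\le\sqrt{T_1T_3}\le\sqrt{2aM^3}+\sqrt2\,M^2a^2.$$
For $q=1$ inequality~(\ref{welch}) gives $M^2/d\le M+M^2a^2+T_2$.
Dividing by $M^2/d$, we obtain
$$1\le\frac dM+(1+\sqrt2)a^2d+d\sqrt{\frac{2a}M}
\le\frac19+\frac{1+\sqrt2}{16}+\frac{\sqrt2}3<1,$$
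a contradiction.

(b) By (a) and monotonicity in $a$ we may assume that
$a\ge1/(4\sqrt d)$. Put $q=\lceil4ea^2d+\log_2(4/a)\rceil$. Then
$q\le d$, so
$$N_q\le(2ed/q)^q\le(2a^2)^{-q}
\qquad\text{and}\qquad a^{2q-1}N_q\le2^{-q}/a\le1/4.$$
By (\ref{odd}) and (\ref{welch}),
$$\frac{M^2}{N_q}\le\sum_{i,j}|g_{ij}|^{2q-1}\le2M+2M^2a^{2q-1}
\le2M+\frac{M^2}{2N_q}.$$
Thus $M\le4N_q\le4a^{-2q}$. Since $8e<22$ and
$\log(1/a)\le\log(4\sqrt d)$, the claim follows.
\end{proof}

\begin{lemma}\label{slow}
For every $\kappa>0$ there are $a_0>0$ and $\lambda_0\ge1$ such that,
for all large $d$,
$$M(d,a)\le d\,e^{\kappa ad}\qquad\text{whenever}\quad
\lambda_0/d\le a\le a_0.$$
\end{lemma}

\begin{proof}
Choose $\lambda_0$ so that $9\lambda\le e^{\kappa\lambda}$ for
$\lambda\ge\lambda_0$. For $a\le1/(4\sqrt d)$ the claim follows from
Lemma~\ref{codes}(a). Choose $a_0\le1/10$ so that
$22a\log(1/a)\le\kappa/2$ for $a\le a_0$. If $a\ge1/(4\sqrt d)$ and $d$
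is large, then $C_0\log^2d\le\kappa ad/2$, and Lemma~\ref{codes}(b)
applies.
\end{proof}

\subsection{Choice of a direction.}

Facets at distance of order $1/\sqrt d$ may each block a fixed
proportion of all directions, so adding up these proportions does not
suffice. Following Gluskin~\cite{G}, we use instead the inequality of
Z.~\v Sid\'ak~\cite{S}: for a centered Gaussian vector
$(X_1,\dots,X_N)$ and any $c_i>0$,
$$\Pr(|X_i|\le c_i\text{ for all }i)\ge\prod_i\Pr(|X_i|\le c_i).$$

\begin{lemma}\label{dir}
Let $w_1,\dots,w_N\in\R^k$ have length at most $1$, and let $b_i>0$.
Suppose that each of the numbers $p_i=\exp(-kb_i^2/8)$ is at most $1/2$,
and that $\sum p_i\le k/20$. Then there is a unit vector $v\in\R^k$ with
$|w_i\cdot v|\le b_i$ for all $i$.
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector in $\R^k$. The inequality
$|w_i\cdot g|\le b_i\sqrt k/2$ fails with probability at most $p_i$. So
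all these inequalities hold with probability at least
$$\prod(1-p_i)\ge\exp\Bigl(-2\sum p_i\Bigr)\ge e^{-k/10}.$$
On the other hand,
$$\Pr(|g|^2\le k/4)\le e^{3k/8}\,{\mathbb E}\,e^{-3|g|^2/2}
=e^{3k/8}\,2^{-k}<e^{-k/10}.$$
Hence some $g$ with $|g|>\sqrt k/2$ satisfies all the inequalities. Take
$v=g/|g|$.
\end{proof}

\subsection{Admissible parameters.}

Consider numbers $s,t,\eta$ and a positive integer $k<d$ such that
\begin{equation}\label{range}
0<t\le\sinh s\le1/20,\qquad0\le\eta\le1/20.
\end{equation}
Here $s$ will be the length of a step, $\artanh t$ the distance we keep
from the walls, and $k$ the dimension of the space of allowed
directions. Put $\theta=\tanh(s/2)$ and
$$S=M(d,4t^2+\eta)\,e^{-kt^2\theta^2/8}
+\sum_jM(d,4^{j+1}t^2+\eta)\,e^{-4^jkt^2/8},$$
where the sum is over all $j\ge1$ with $2^jt<2\sinh s$. All second
arguments of $M$ here are less than $1/10$. We call the parameters
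{\it admissible} if
$$S\le k/20\qquad\text{and}\qquad e^{-kt^2\theta^2/8}\le1/2.$$

\begin{lemma}\label{acute}
For every $\eps\in(0,1)$ there are $s$ and $\lambda$ such that the
parameters
$$s,\qquad t=\sqrt{\lambda/d},\qquad\eta=0,\qquad
k=\lceil\eps d/2\rceil$$
are admissible for all large $d$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{slow} with $\kappa=\eps/128$. Fix $s$ so that
$\sinh s\le1/20$ and $16\sinh^2s\le a_0$. Let $\lambda\ge\lambda_0$ be
fixed and let $d$ be large. Estimating the first term of $S$ by
Lemma~\ref{codes}(a) and the others by Lemma~\ref{slow}, we get
$$S\le36\lambda d\,e^{-\eps\lambda\theta^2/16}
+d\sum_{j\ge1}e^{-4^j\eps\lambda/32}.$$
If $\lambda$ is large enough in terms of $\eps$ and $s$, the right-hand
side is at most $\eps d/40\le k/20$, and
$e^{-\eps\lambda\theta^2/16}\le1/2$.
\end{proof}

\begin{lemma}\label{obtuse}
There are absolute constants $s$, $A$ and $\eta_0>0$ with the following
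property. Let $0<\eta\le\eta_0$, $t=A\eta\sqrt{\log(1/\eta)}$ and
$k=d-1$. Then (\ref{range}) holds, and $S\le e^{-cd}$ for all large $d$,
where $c=c(\eta)>0$. In particular, the parameters are admissible for
large $d$.
\end{lemma}

\begin{proof}
If $a=\tau^2+\eta\le1/10$ then
$a^2\log(1/a)\le4\tau^4\log(1/\tau)+2\eta^2\log(1/\eta)$. So by
Lemma~\ref{codes}(b),
$$\log M(d,\tau^2+\eta)\le
d\,\bigl(88\tau^4\log(1/\tau)+44t^2/A^2\bigr)+C_0\log^2d.$$
We choose the constants in the following order.
\begin{itemize}
\item[1.] Fix $s$ so that $\sinh s\le1/20$ and
$88\tau^2\log(1/\tau)\le1/200$ for $\tau\le4\sinh s$.
\item[2.] Fix $A$ so that $44/A^2\le\theta^2/32$.
\item[3.] Fix $\eta_0\le1/20$ so that $t\le\sinh s$ and
$88\cdot16\,t^2\log(1/(2t))\le\theta^2/32$ for all $\eta\le\eta_0$.
\end{itemize}
Take $\tau=2t$. The logarithm of the first term of $S$ is at most
$$t^2\theta^2\Bigl(\frac d{16}-\frac{d-1}8\Bigr)+C_0\log^2d.$$
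Take $\tau=2^{j+1}t$. Since $1/50+1/32<1/16$, the logarithm of the
$j$-th term of the sum is at most
$$4^jt^2\Bigl(\frac d{16}-\frac{d-1}8\Bigr)+C_0\log^2d.$$
The number $t$ and the number of terms do not depend on $d$, which
proves the lemma.
\end{proof}

\section{Proof of Theorems~A,~B and~C.}
\label{proof}

We first show that, for admissible parameters, a polytope has infinite
volume as soon as one of its interior points is near few walls. Together
with Lemmas~\ref{acute} and~\ref{obtuse}, this gives Theorems~A and~C.
Then we examine the center of a largest inscribed ball and deduce
Theorem~B. The corollaries are proved last.

\subsection{Escaping to infinity.}

Fix parameters satisfying~(\ref{range}) and an $\eta$-acute system,
which may be infinite. For $x\in P$ we say that a wall is {\it near} $x$
if $t_i<t$. Put
$$I=\{i\mid t\le t_i<2\sinh s\},\qquad
b_i=\frac{t_i\cosh s-t}{\sinh s}.$$

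\begin{prop}\label{step}
\begin{itemize}
\item[(a)] The set $I$ is finite, $b_i\ge t\theta$ for $i\in I$, and
$\sum_{i\in I}e^{-kb_i^2/8}\le S$.
\item[(b)] Let $v$ be a unit tangent vector at $x$ with
$u_i\cdot v\le b_i$ for all $i\in I$, and let
$x'=x\cosh s+v\sinh s$. If a wall is not near $x$, then $x'$ lies on its
inner side at distance at least $\artanh t$ from it.
\end{itemize}
\end{prop}

\begin{proof}
If $t_i\ge t$ then $b_i\ge t(\cosh s-1)/\sinh s=t\theta$. If
$t_i\ge2t$ then
\begin{equation}\label{far}
b_i\ge\frac{t_i}{2\sinh s}\ge t_i.
\end{equation}
By~(\ref{code}), at most $M(d,\tau^2+\eta)$ walls have $t_i\le\tau$.
Split $I$ into the part with $t_i<2t$ and the parts with
$2^jt\le t_i<2^{j+1}t$, $j\ge1$. Their contributions are bounded by the
corresponding terms of $S$. This proves (a).

If $t_i\ge2\sinh s$ then $t_i\ge2t$, so $b_i\ge1$ by~(\ref{far}). Hence
$u_i\cdot v\le b_i$ for every wall that is not near $x$. For such a
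wall~(\ref{move}) gives
$$-\la x',e_i\ra\ge t\cosh r_i\ge t\cosh(\artanh t)=\sinh(\artanh t),$$
which proves (b).
\end{proof}

\begin{prop}\label{escape}
Suppose that the parameters are admissible and that $P$ is an
$\eta$-acute polytope of finite volume. Then at least $d-k$ walls are
near every interior point of $P$.
\end{prop}

\begin{proof}
Suppose that at most $d-k-1$ walls are near an interior point $x_0$. Let
$r>0$ be the smaller of $\artanh t$ and the distance from $x_0$ to the
boundary of $P$. We construct points $x_l\in P$ such that
\begin{itemize}
\item[(1)] every wall near $x_l$ is near $x_0$;
\item[(2)] every wall is at distance at least $r$ from $x_l$;
\item[(3)] $\cosh\operatorname{dist}(x_0,x_l)=\cosh^ls$.
\end{itemize}

Suppose that $x_l$ is constructed. By (1), there is a $k$-dimensional
subspace $E$ of the tangent space at $x_l$ which is orthogonal to the
vectors $u_i$ of all near walls and, if $l>0$, to the direction towards
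$x_0$. By Prop.~\ref{step}(a), Lemma~\ref{dir} applies to the
projections to $E$ of the vectors $u_i$, $i\in I$. It gives a unit
vector $v\in E$ with $u_i\cdot v\le b_i$ for all $i\in I$. Put
$x_{l+1}=x_l\cosh s+v\sinh s$.

By Prop.~\ref{step}(b), a wall that is not near $x_l$ is not near
$x_{l+1}$, and it is not crossed. For a wall near $x_l$ we have
$u_i\cdot v=0$, so by~(\ref{move}) the hyperbolic sine of the signed
distance to it is multiplied by $\cosh s$. Therefore $x_{l+1}\in P$, and
(1) and (2) hold. Condition (3) follows from the hyperbolic Pythagorean
theorem.

By (2) and (3), $P$ contains infinitely many disjoint balls of radius
$r$. This contradicts the finiteness of its volume.
\end{proof}

\subsection{Acute and slightly obtuse angles.}

\begin{proof}[Proof of Theorem~A]
We may assume that $\eps<1$. Take the parameters of Lemma~\ref{acute}.
For large $d$ we have $d-k\ge(1-\eps)d$ and
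$\artanh t\le2\sqrt{\lambda/d}$. By Prop.~\ref{escape} and
Lemma~\ref{foot}, every interior point of $P$ is within distance
$2\sqrt{\lambda/d}$ of at least $(1-\eps)d$ facets. Since $P$ has
finitely many facets, the same holds for boundary points.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Take the parameters of Lemma~\ref{obtuse}. By Prop.~\ref{escape}, at
least one wall is near every interior point. So the inradius is at most
$\artanh t\le2A\eta\sqrt{\log(1/\eta)}$. The lower bound and the equality
$\rho(d,1/2)=\infty$ follow from~(\ref{lower}).
\end{proof}

\subsection{The largest inscribed ball.}

Let $P\subset\H^d$ be an acute-angled polytope of finite volume. For
$r>0$, the points of $P$ at distance at least $r$ from the boundary form
a compact set. Hence $P$ contains a ball of maximal radius. Denote its
center by $x$ and its radius by $r$, and let $J$ be the set of walls
tangent to it.

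The {\it diagram} of $J$ has vertex set $J$. Two vertices are joined by
an edge of weight $-2\la e_i,e_j\ra$ if this number is non-zero. The
following is an extremal argument of the kind used in the
Kazhdan--Margulis theorem.

\begin{prop}\label{center}
The diagram of $J$ is connected and has at least $d+1$ vertices, and the
Gram matrix of $J$ is not positive semidefinite. Moreover, every convex
combination $z$ of the vectors $e_i$, $i\in J$, satisfies
$\la z,z\ra\ge-\sinh^2r$.
\end{prop}

\begin{proof}
Suppose that a unit vector $v$ has $u_i\cdot v\le0$ for all $i\in J$.
By~(\ref{move}), a short step in the direction $v$ increases the distance
to all walls of $J$, which contradicts the maximality of $r$. So the
origin is an interior point of the convex hull of the $u_i$, $i\in J$.
Therefore $|J|\ge d+1$, and $\sum a_iu_i=0$ for some $a_i>0$ with
$\sum a_i=1$. Thus
$$\sum_{i\in J}a_ie_i=x\sinh r.$$
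This vector has negative square, so the Gram matrix is not positive
semidefinite.

Suppose that $J$ is a union of two non-empty mutually orthogonal parts,
and let $z_1,z_2$ be the corresponding partial sums. Then
$\la z_1,z_1\ra=\la z_1,x\ra\sinh r<0$, and the same holds for $z_2$.
But $\R^{d,1}$ contains no two orthogonal vectors of negative square. So
the diagram is connected.

Finally, a convex combination $z$ is the sum of $x\sinh r$ and a tangent
vector at $x$, which gives the last claim.
\end{proof}

\begin{prop}\label{inradius}
For every $\delta\in(0,\pi/4)$ there are $r_0>0$ and $n$ with the
following property. If $d\ge n$ and the dihedral angles of $P$ are as in
Theorem~B, then $r\ge r_0$.
\end{prop}

\begin{proof}
Put $w=2\cos(\pi/4-\delta)>\sqrt2$, and fix $n\ge5$ with
$w^2>2n/(n-1)$. Every edge of the diagram of $J$ has weight $1$,
$\sqrt2$, or at least $w$. To a weighted graph with weight matrix $W$ we
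associate the Gram matrix with diagonal entries $1$ and off-diagonal
entries $-W_{ij}/2$.

We claim that there is a finite list of weighted graphs, depending only
on $\delta$, with two properties. None of their Gram matrices is
positive semidefinite, and one of them is obtained from the diagram of
$J$ by deleting vertices and edges and decreasing weights.

\smallskip
\noindent
{\bf Case 1:} some edge has weight at least $w$. By Prop.~\ref{center},
this edge belongs to a subtree with $n$ vertices. Decrease its weight to
$w$ and the other weights of the subtree to $1$. There are finitely many
such weighted trees.

Suppose that the Gram matrix of the tree is positive semidefinite.
Replace $w$ by $\sqrt2$. This strictly decreases the Perron--Frobenius
eigenvalue of $W$, so we obtain a connected elliptic Coxeter diagram
with $n\ge5$ vertices and a double edge. It must be $B_n$. But
$\det B_n(w)<0$ by~(\ref{det}), a contradiction.

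\smallskip
\noindent
{\bf Case 2:} all weights are $1$ or $\sqrt2$. Then the diagram of $J$ is
a Coxeter diagram. Take a minimal subdiagram whose Gram matrix is not
positive semidefinite. It is a Lann\'er or quasi-Lann\'er diagram, and
such diagrams have at most $10$ vertices \cite[\S\S6.8, 6.9]{H}. Again
there are finitely many possibilities, and the claim is proved.

\smallskip
By the Perron--Frobenius theorem, each Gram matrix from the list takes a
negative value on some non-negative vector with coordinate sum $1$. As
the list is finite, these values are at most $-\sigma$ for some
$\sigma=\sigma(\delta)>0$. Increasing the weights or restoring edges can
only decrease them. So there is a convex combination $z$ of the vectors
$e_i$, $i\in J$, with $\la z,z\ra\le-\sigma$. By Prop.~\ref{center},
$\sinh^2r\ge\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
We may assume that $\delta<\pi/4$. For large $d$, Prop.~\ref{inradius}
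and Theorem~A give $r_0\le r\le C/\sqrt d$, which is impossible. The case
$\delta=0$ was treated in Section~\ref{ex}.
\end{proof}

\subsection{Applications.}

\begin{proof}[Proof of Corollary~\ref{iso}]
Apply Theorem~A with $\eps=1/2$, and put $r=C/\sqrt d$. By
Lemma~\ref{foot}, the points of $P$ within distance $r$ of a facet $F$
lie in the one-sided collar of width $r$ over $F$. The volume of this
collar is
$$\Area(F)\int_0^r\cosh^{d-1}\tau\,d\tau\le\Area(F)\,r\,e^{C^2/2}.$$
Every point of $P$ lies in at least $d/2$ collars. Therefore
$$\frac d2\Vol(P)\le\frac{C\,e^{C^2/2}}{\sqrt d}\Area(\partial P).$$

For optimality, take the cube $[-a,a]^d$ with $a=1/(2\sqrt d)$ in the
Klein model. The volume density is $(1-|y|^2)^{-(d+1)/2}$. On the facets
it is at least the area density. Along a segment in the cube parallel to
an axis it changes by a factor of at most $(1+1/(3d))^{(d+1)/2}<2$. So
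each facet has area at most $\Vol(P)/a$, and
$\Area(\partial P)\le4d^{3/2}\Vol(P)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{balls}]
In the upper half-space model of $\H^{m+1}$, the exteriors of the
hemispheres over the given balls form a $0$-acute system, since
$$\la e_i,e_j\ra=\frac{\rho_i^2+\rho_j^2-|z_i-z_j|^2}{2\rho_i\rho_j}.$$
We regard it as $\eta_0$-acute and take the parameters of
Lemma~\ref{obtuse} with $\eta=\eta_0$ and $k=m$. Then $S\le e^{-c'm}$ for
an absolute constant $c'>0$.

Let $x\in P$ be a point with no near walls. Call a horizontal unit
vector $v$ at $x$ {\it good} if $u_i\cdot v\le b_i$ for all $i\in I$. A
uniformly random $v$ violates the $i$-th inequality with probability at
most $e^{-mb_i^2/2}$ \cite[Lemma~2.2]{B}. By Prop.~\ref{step}, $v$ is
good with probability at least $1-S$, and a step of length $s$ in a good
direction again leads to a point of $P$ with no near walls.

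Fix $\xi_0\in\R^m$ and start at the point of height $2$ above $\xi_0$.
Its distance to every wall is at least $\log2>\artanh t$. At each step,
choose the direction $v_l$ uniformly among the good ones. Put
$q=1/\cosh s$. A step multiplies the height by $q$, and it shifts the
point horizontally by $\tanh s$ times the old height. So the walk
converges to the boundary point
$$\xi=\xi_0+2\tanh s\sum_{l\ge0}q^lv_l.$$
The walk stays in $P$, so $\xi$ belongs to none of the open balls. The
tail of the series starting at $l=L$ moves the point by at most $Rq^L$,
where $R=2\coth(s/2)$. In particular, $|\xi-\xi_0|\le R$.

Let $\xi^*$ be given by the same series with independent uniformly
distributed $v_l$. It has a bounded density. Indeed, the Fourier
transform of the uniform measure on a sphere is $O(|\zeta|^{-(m-1)/2})$,
so a product of five such transforms is integrable.

The law of our first $L$ directions has density at most $(1-S)^{-L}$
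with respect to the uniform law. Hence, for every $z\in\R^m$,
\begin{align*}
\Pr\bigl(|\xi-z|\le q^L\bigr)
&\le(1-S)^{-L}\Pr\bigl(|\xi^*-z|\le(1+2R)q^L\bigr)\\
&\le C_m(1-S)^{-L}q^{mL},
\end{align*}
where $C_m$ does not depend on $z$ or $L$. By the mass distribution
principle, the uncovered points within distance $R$ of $\xi_0$ form a
set of Hausdorff dimension at least
$$m-\frac{\log(1/(1-S))}{\log\cosh s}.$$
For a suitable $c>0$ and large $m$ this is at least $m-e^{-cm}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{surf}]
By the Hodge index theorem, the real N\'eron--Severi space with the
negative of the intersection form is $\R^{n-1,1}$. The closed cone of
curves is polyhedral and contains the positive cone, which is round
since $n\ge3$. So its extremal rays have negative self-intersection, and
they are spanned by irreducible curves $E$ \cite[II.4.12]{Ko}.

The nef cone is defined by these curves and lies in the closed positive
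cone. It therefore determines a polytope of finite volume in $\H^{n-1}$.
This polytope is acute-angled because distinct irreducible curves have
non-negative intersection number. The hyperbolic sine of the distance
from the point $H/\sqrt{H^2}$ to the wall of $E$ equals
$H\cdot E/\sqrt{H^2|E^2|}$. It remains to apply Theorem~A with
$\eps=1/2$.
\end{proof}

\end{document}
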